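\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\head}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\stat}[2]{\medskip\noindent\textbf{#1} \textit{#2}\medskip}
\newcommand{\pf}{\noindent\textit{Proof.} }

\begin{document}

\begin{center}
{\large\textbf{Local Isometric Embedding in $\R^3$ at a Zero of the Gaussian Curvature: Monotonicity Suffices, Finite Order Does Not}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a smooth two-dimensional metric has a $C^\infty$ local isometric embedding in $\R^3$ whenever its Gaussian curvature is, up to a positive factor, monotone along a nonvanishing vector field. Neither the order of vanishing nor the number of sign changes is restricted. The same condition solves the local problem of prescribed Gaussian curvature. We also disprove the conjecture that finite order vanishing at a point suffices, by constructing a smooth metric whose curvature vanishes to second order and which has no $C^3$ local isometric immersion.
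\end{abstract}

\head{0. Introduction}

Let $g$ be a smooth metric near the origin of the plane, with Gaussian curvature $K$. Is some neighborhood of the origin isometric to a surface in $\R^3$? The answer is classical, and affirmative, if $g$ is analytic or $K(0)\ne0$; see [5]. At a zero of $K$, most results give \emph{sufficiently smooth} embeddings. These are of class $C^r$ for each finite $r$, on a neighborhood that may shrink as $r$ grows.

C.-S. Lin [12], [13] obtained such embeddings when $K\ge0$ or $\nabla K(0)\ne0$. Khuri [9] and Han [3] did so when $K$ vanishes to finite order along a smooth curve. Han [4] and Khuri [11] allowed a change of sign of infinite order, the latter under the condition $VK\ge\epsilon(|\nabla K|+|K|)$ for a vector field $V$. Critical points whose Hessian has a negative eigenvalue are treated in [10], two transversal curves in [7], and certain cusps in [14]. Smooth embeddings are known for a clean change of sign [16] and under the finite order hypotheses of [6] and [8], and [7] credits Han with a smooth version of the theorem for one curve.

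In the other direction, a recent preprint of OpenAI [17] constructs a smooth metric with no $C^\infty$ local isometric immersion. Its curvature vanishes to infinite order at the origin. (A counterexample was announced earlier in the preprint [15], but is absent from its authors' later published paper.) Our first result is the following.

\stat{Theorem 0.1.}{Let $g\in C^\infty$. Suppose that there are a smooth function $h$ and a smooth vector field $V$, with $V(0)\ne0$, such that near the origin
\[VK\ge hK.\tag{1}\]
Then $g$ has a $C^\infty$ local isometric embedding into $\R^3$.}

\noindent\textbf{Remark.} In coordinates with $V=-\p_x$, condition (1) says that $K=\lambda\kappa$, with $\lambda>0$ smooth and $\kappa_x\le0$. The hypothesis of [9] is the case $\kappa=\pm y^{n+1}$, and that of [11] implies (1) with $h=0$. Here $\kappa$ may be any smooth function of $y$, even one with infinitely many sign changes. Another example is $\kappa=\kappa_1(y)+\kappa_2(x)$, with $\kappa_1$ arbitrary and $\kappa_2$ monotone. This includes all the cusps $\pm y^2-x^{2j+1}$.

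\stat{Theorem 0.2.}{If $K\in C^\infty$ satisfies $(1)$, then near the origin $K$ is the Gaussian curvature of a $C^\infty$ graph in $\R^3$.}

Both theorems concern the equation
\[\det(z_{ij}-\Gamma^k_{ij}z_k)=Kf(x,y,z,\nabla z),\tag{2}\]
where $\Gamma^k_{ij}$ are the Christoffel symbols of a metric $g$. For Theorem 0.2, $g$ is Euclidean and $f=(1+|\nabla z|^2)^2$. For Theorem 0.1, we take $f=(1-|\nabla_gz|^2)\det g$. Then (2) is the Darboux equation. When $|\nabla_gz|<1$ it says that $g-dz^2$ is flat, and Euclidean coordinates for this metric, together with $z$, give the embedding. So it is enough to prove

\stat{Theorem 0.3.}{Let $K\in C^\infty$ satisfy $(1)$, let $g$ be a smooth metric whose curvature is a smooth multiple of $K$, and let $f$ be smooth and positive near $0$. Then $(2)$ has a $C^\infty$ local solution, with $|z|+|\nabla z|$ as small as desired.}

The natural extension of [9] would assume only that $K$ vanishes to finite order \emph{at the origin}. Local solvability in this generality is conjectured in [10, remark after Theorem 1.3]. For the embedding problem it fails, already at order two.

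\stat{Theorem 0.4.}{Let $g_0$ be a smooth metric. Suppose that the origin is a limit of other points at which $K=0$, $\nabla K=0$ and $\nabla^2K\ge0$. Then there is a smooth function $u$, arbitrarily small in $C^\infty$ and vanishing to infinite order at $0$, such that $e^{2u}g_0$ has no $C^4$ isometric immersion into $\R^3$ on any neighborhood of $0$. If $\nabla^2K(0)\ne0$, then $u$ can be chosen so that there is none of class $C^3$.}

\stat{Corollary 0.5.}{$(i)$ For each $N\ge2$ there is a smooth metric with no $C^4$ local isometric immersion, whose curvature has Taylor series $y^N$. For $N=2$ we may replace $C^4$ by $C^3$.\\
$(ii)$ A $2$-jet of $K$ guarantees sufficiently smooth local embeddings if and only if it is not the square of a linear form (the zero form included).}

For $(i)$, take $g_0=dy^2+G(y)^2dx^2$ with $G''=-y^NG$ and $G(0)=1$. Part $(ii)$ follows from $(i)$, the classical case, [12], [13] and [10, Theorem 1.3].

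The remark in [10] also asserts, without proof, that $\nabla^2K(0)\ne0$ is sufficient, and this is repeated in the introduction of [7]. Corollary 0.5 contradicts that assertion. It does not affect the theorems proved in those papers.

We consider only smooth data, and we do not treat the more general lower order terms of [9, Theorem 0.3]. We leave open the case of a general $K$ that is analytic in some smooth coordinates. We also leave open the existence of smooth embeddings under the sole assumption $K\ge0$ or $K\le0$.

In \S1 we reduce the linearization of (2) to a canonical form, following [9] and [7, Lemma 2.1]. In \S2 and \S3 we invert it using a multiplier directed \emph{along} $V$. The multiplier is chosen so that $K$ drops out of the leading terms except through (1). The iteration is carried out in \S4.

Theorem 0.4 is proved in \S5 and \S6. The plan is that of [17]: prove regularity from two sides of a region of negative curvature surrounded by positive curvature, and then perturb the metric in between. The weight vanishing on a flow line, and the way it is matched to an elliptic estimate, also appear there. We add two things. A single small round disc obstructs immersions of every orientation, and such discs can be hidden in a curvature of finite order. Also, our estimates start from $C^3$ immersions, whereas those of [17] concern smooth solutions bounded in $C^8$.

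\head{1. Reduction to Canonical Form}

In \S\S1--4 we assume $K(0)=0$, the other case being classical. Write $K=\lambda\kappa$ as in the Remark. Let $Q_a=[-a,a]\times[-1,1]$, and let $|\cdot|_m$ be the $C^m$ norm. Substitute $(\varepsilon x,\varepsilon y,\varepsilon^2z)$ for $(x,y,z)$ and put $z=x^2/2+w$. Then (2) becomes
\[\Phi(w):=\det(z_{ij}-\Gamma_{ij}^kz_k)-\kappa F(x,y,z,\nabla z)=0,\tag{3}\]
which we shall solve on $Q_1$. Here $g$ and $\kappa$ now stand for $g_{ij}(\varepsilon x,\varepsilon y)$ and $\kappa(\varepsilon x,\varepsilon y)$, and $F=(\lambda f)(\varepsilon x,\varepsilon y,\varepsilon^2z,\varepsilon\nabla z)$.

On bounded sets, up to $O(\varepsilon)$ in every $C^m$ norm, $g$ is a constant metric, $F$ is a positive constant and $\kappa$ is zero. The curvature $K_g$ of $g$ equals $\kappa$ times a function that is $O(\varepsilon)$ in the same sense. We still have $\kappa_x\le0$. Constants below are independent of $\varepsilon$ and $w$.

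Functions on $Q_1$ are extended to $Q_4$ by Seeley's operator [19], which is bounded in every $C^m$. We use the interpolation inequalities and their consequence
\[|u|_{i+a}|v|_{l+b}\le C(|u|_{i+a+b}|v|_l+|u|_i|v|_{l+a+b}).\tag{4}\]
Call a function $a$ depending on $(\varepsilon,w)$ \emph{tame} if there are $d$ and $\eta>0$ such that $|a|_m\le C_m(1+|w|_{m+d})$ for all $m$, whenever $\varepsilon+|w|_d\le\eta$. Tameness is preserved by differentiation, integration, products and composition, and by passing to the flow of a vector field or the inverse of a map near the identity; see [2, Part II]. For a tame map $\rho$ one has $|u\circ\rho|_m\le C_m(|u|_m+|w|_{m+d}|u|_1)$. We shall increase $d$ and decrease $\eta$ finitely many times.

\stat{Lemma 1.1.}{If $\varepsilon+|w|_d\le\eta$, there are a diffeomorphism $\rho$ of $Q_3$ into $Q_4$ with $\rho(Q_2)\supset Q_1$, positive functions $\alpha,\mu,\sigma$, and an operator
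\[\cL=\p_y^2+\p_sk\p_s+ck\p_s+e,\qquad k_s\le hk,\tag{5}\]
on $Q_3$, such that
\[\Phi'(w)u=\Big[\sigma\cL\Big(\frac{u\circ\rho}{\mu}\Big)\Big]\circ\rho^{-1}+|g|^{1/2}\p_x\Big(\frac{\Phi(w)u_x}{\alpha|g|}\Big),\tag{6}\]
where $|g|=\det g$. All of $\rho^{\pm1},\alpha^{\pm1},\mu^{\pm1},\sigma^{\pm1},k,h,c,e$ are tame, and $|k|_4+|h|_4+|c|_4+|e|_4\le C\eta$.}

\pf Let $A^{ij}$ be the cofactor matrix of $\nabla_i\nabla_jz$. The tensor $A^{ij}/|g|=g^{ij}\Delta z-\nabla^i\nabla^jz$ has divergence $-K_g\nabla^jz$, by the Ricci identity. With $a^{ij}=|g|^{-1/2}A^{ij}$ this gives
\[A^{ij}\nabla_i\nabla_ju=|g|^{1/2}\p_i(a^{ij}u_j)+|g|K_g\langle\nabla z,\nabla u\rangle .\]
Put $\alpha=a^{22}$, $p=a^{12}/\alpha$, $D=\p_y+p\p_x$ and $\beta=F/(\alpha|g|)$. Since $\det(a^{ij})=(\Phi+\kappa F)/|g|$, we have $a^{11}=\alpha p^2+\beta\kappa+\Phi/(\alpha|g|)$. Hence $|g|^{-1/2}\Phi'(w)u$ is the sum of $\p_x(\Phi u_x/(\alpha|g|))$ and
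\[(D+p_x)(\alpha Du)+\p_x(\beta\kappa u_x)+\kappa(b_1u_x+b_2Du+b_0u),\]
where the $b_i$ are tame and vanish when $\varepsilon=0$.

Let $\rho(s,y)=(X(s,y),y)$, where $X_y=p(X,y)$ and $X(s,0)=s$. Since $p$ is small, $\rho$ has the stated mapping properties and $X_s>0$. In the new coordinates $D=\p_y$ and $\p_x=X_s^{-1}\p_s$. After division by $\alpha$, the last display becomes
\[u_{yy}+a_0u_y+(ku_s)_s+c_0ku_s+\alpha^{-1}\kappa b_0u,\]
where
\[k=\frac{\beta\kappa}{\alpha X_s^2},\qquad a_0=\frac{D\alpha+\kappa b_2}{\alpha}+p_x,\qquad c_0=\p_s\log(\alpha X_s)+\frac{X_sb_1}{\beta}.\]
Conjugation by $\mu=\exp(-\frac12\int_0^ya_0)$ removes $a_0u_y$, replaces $c_0$ by $c=c_0+2\mu_s/\mu$, and alters the zeroth order term. This gives (6) with $\sigma=|g|^{1/2}\alpha\mu$.

As $\p_s\kappa=X_s\kappa_x\le0$, the inequality in (5) holds with $h=\p_s\log(\beta/(\alpha X_s^2))$. Tameness follows from the formulas. The last bound holds because $k,h,c,e$ vanish when $\varepsilon=0$ and $w=0$. q.e.d.

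\head{2. Linear Theory}

We now write $x$ for $s$. Let $N_m=|k|_m+|h|_m+|c|_m+|e|_m$, and assume that $N_4$ is less than a small absolute constant. Given $f\in C^\infty(Q_3)$, we wish to solve $\cL u=f$ on $Q_2$.

Fix a smooth nondecreasing $\chi:\R\to[-3,3]$, with $\chi(x)=x$ for $|x|\le2$ and $\chi'=0$ for $|x|\ge4$. Replace $k$ by $k(\chi(x),y)$, and replace each $a\in\{h,c,e,f\}$ by $\chi'(x)a(\chi(x),y)$. Nothing changes on $Q_2$. On the whole strip $\R\times[-1,1]$ we now have
\[\varrho:=hk-k_x\ge0,\]
and $k_x,h,c,e,f$ vanish for $|x|\ge4$.

Integrals are taken over the strip, and $\|v\|^2=\int e^{-x}v^2$. Let $\mathcal H$ be the space of functions $v$ vanishing on $y=\pm1$ for which $\sum_{j\le3}\|\p_x^jv\|+\|v_{yy}\|$ is finite. For these, Poincar\'e's inequality gives $\int v^2dy\le\frac12\int v_y^2dy$ for almost every $x$.

We regularize $\cL$ by adding $\nu\p_x^3$, with $0<\nu\le1$. Differentiating $m$ times in $x$ then leads to the operator
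\[\cL_m=\nu\p_x^3+\p_y^2+k\p_x^2+B\p_x+e_m,\tag{7}\]
where
\[B=(m+1)k_x+ck,\qquad e_m=e+\tbinom{m+1}2k_{xx}+m(ck)_x .\]
In particular $\cL_0=\nu\p_x^3+\cL$.

Let $\tau(x)\ge1$ be smooth and equal to $1$ for $|x|\ge5$. Define
\[W=\exp\Big(-\int_0^x\tau\Big),\qquad\gamma=(m+\tfrac12)h+c,\qquad\theta=(\tfrac12\tau+\gamma)W .\]
The weight $W$ is comparable to $e^{-x}$.

\stat{Lemma 2.1.}{For $v\in\mathcal H$,
\begin{align*}
-\int(Wv_x+\theta v)\cL_mv={}&\int W\big[(\tau+\gamma)v_y^2+(m+\tfrac12)\varrho v_x^2+\nu v_{xx}^2\big]-\int Zv^2\\
&-\frac\nu2\int\big[(W''+3\theta_x)v_x^2-\theta_{xxx}v^2\big],\tag{8}
\end{align*}
where
\[Z=W\big[(\tau+\gamma)e_m+\tfrac12\gamma_{yy}-\tfrac12\p_xe_m\big]+\tfrac12(\theta k)_{xx}-\tfrac12(\theta B)_x.\tag{9}\]}

\pf By density we may take $v$ smooth with bounded support. Integrate by parts in $\int(Wv_x+\theta v)\cL_mv$. There are no boundary terms, because $v=v_x=0$ on $y=\pm1$. There is no term in $v_xv_y$, because $W_y=0$.

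The coefficient of $v_y^2$ is $\frac12W'-\theta=-(\tau+\gamma)W$. Apart from terms containing $\nu$, the coefficient of $v_x^2$ is
\[-\tfrac12(Wk)_x+WB-\theta k=(m+\tfrac12)W(k_x-hk),\]
and that of $v^2$ is $\frac12\theta_{yy}+\frac12(\theta k)_{xx}-\frac12(\theta B)_x+\theta e_m-\frac12(We_m)_x=Z$. Finally,
\[\int(Wv_x+\theta v)v_{xxx}=\int\big[-Wv_{xx}^2+\tfrac12(W''+3\theta_x)v_x^2-\tfrac12\theta_{xxx}v^2\big].\]
q.e.d.\medskip

For every $\delta>0$ we have $\|v_x\|^2\le\delta\|v_{xx}\|^2+C_\delta\|v\|^2$. The second line of (8) is therefore bounded by $\frac\nu2\int Wv_{xx}^2+C\nu\|v\|^2$, with $C=C(m,\tau)$. It can be absorbed once $\nu$ is small, depending on $m$ and $\tau$.

Take $m=0$ and $\tau=1$. Then $|\gamma|+|Z|/W\le CN_4$, so for small $\nu$
\[\|v_y\|^2+\|\varrho^{1/2}v_x\|^2+\nu\|v_{xx}\|^2\le C\Big|\int(Wv_x+\theta v)\cL_0v\Big|.\tag{10}\]

\stat{Lemma 2.2.}{For small $\nu$, the equation $\cL_0u=f$ has a solution with $\p_x^mu\in\mathcal H$ for all $m$.}

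\pf Conjugate $T=\nu\p_x^3+\p_y^2$ by $e^{x/2}$. Take the Fourier transform in $x$ and the sine series in $y$. The resulting symbol is $\nu(i\xi+\frac12)^3-n^2\pi^2/4$, $n\ge1$, and its modulus is at least $c_\nu(|\xi|^3+n^2)$. So $T$ is an isomorphism from $\mathcal H$ onto $L^2(e^{-x})$.

For $0\le t\le1$, the operator $T_t=T+t(\cL_0-T)$ has the same form as $\cL_0$, with $k,e$ replaced by $tk,te$. By (10),
\[\|v\|+\|v_x\|+\|v_{xx}\|\le C_\nu\|T_tv\|.\]
Since $T_t-T$ contains only $x$-derivatives of order at most two, it follows that $\|v\|_{\mathcal H}\le C_\nu\|T_tv\|$, uniformly in $t$. The method of continuity gives a solution $u\in\mathcal H$. Each use of the formula $u=T^{-1}(f-(\cL_0-T)u)$ gains one $x$-derivative. q.e.d.

\head{3. The Moser Estimate}

Let $u$ be given by Lemma 2.2. Put $u_m=\p_x^mu$ and
\[E_m^2=\|\p_yu_m\|^2+\|\varrho^{1/2}u_{m+1}\|^2+\nu\|u_{m+2}\|^2,\]
so that $\|u_m\|\le E_m$. We shall estimate every $E_m$ with no further smallness assumption on the coefficients. This is what yields $C^\infty$ solutions.

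\stat{Proposition 3.1.}{For each $m$, and for $\nu$ small depending on $m$,
\[E_m\le C_mR_m,\qquad R_m:=|f|_{m+1}+\sum_{j<m}(1+N_{m+3-j})E_j,\]
where $C_m$ depends only on $m$.}

\pf For $m=0$, integrate by parts on the right of (10). Now let $m\ge1$ and $v=u_m$. By the Leibniz rule,
\[\cL_mv=\p_x^mf-\sum_{j<m}e_{m,j}u_j,\qquad|e_{m,j}|_i\le CN_{m+2-j+i},\tag{11}\]
and $e_{m,j}=0$ for $|x|\ge4$. Call a term \emph{negligible} if it is bounded by $C(E_m+R_m)R_m$, where $C$ may depend on $m$ and $\tau$.

Insert (11) in the left side of (8), and move the derivative off $v_x$. The result is $-\int We_{m,m-1}v^2$ plus negligible terms.

Next consider $Z$. Substituting $k_x=hk-\varrho$ in (9) gives
\[Z=W\big[(\tau+\gamma)e+\tfrac12\gamma_{yy}-\tfrac12\p_xe_m\big]+W(ak+a'\varrho+a''\varrho_x),\]
where $a,a',a''$ are bounded in $C^1$ in terms of $m$ and $\tau$. We claim that the last three terms contribute negligibly. First,
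\[\Big|\int Wa'\varrho v^2\Big|\le CE_{m-1}^2 .\]
Second,
\[\Big|\int Wa''\varrho_xv^2\Big|=\Big|\int\varrho\,(Wa''v^2)_x\Big|\le CE_{m-1}(E_{m-1}+E_m).\]
Third,
\[\int Wakv^2=-\int(Wak)_xu_{m-1}u_m-\int Wau_{m-1}\,ku_{m+1}.\]
The first integral on the right is negligible. For the second, equation (11) with $m-1$ in place of $m$ gives
\[ku_{m+1}=-\p_y^2u_{m-1}+G,\qquad\|G\|\le C(E_m+R_m).\]
One integration by parts in $y$ proves the claim.

The remaining terms in $v_y^2$ and $v^2$ are
\[\int W\big[(\tau+\gamma)(v_y^2-ev^2)-Yv^2\big],\qquad Y=\tfrac12\gamma_{yy}-\tfrac12\p_xe_m-e_{m,m-1}.\]
Both $Y$ and $\gamma$ vanish for $|x|\ge4$. Moreover $|Y|+|\gamma|\le A_m$, for a constant $A_m$ that does not depend on $\tau$. Choose $\tau=1+A_m$ on $|x|\le4$.

Since $|e|\le1$, Poincar\'e's inequality on each vertical segment bounds the last integral below by $c_m\|v_y\|^2$. Here we use that $\tau+\gamma\ge1$, and that on each segment the constant $A_m$ may be taken to dominate $2\sup|\gamma|+\sup|Y|$. Now take $\nu$ small. Then (8) gives $E_m^2\le C(E_m+R_m)R_m$. q.e.d.

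\stat{Theorem 3.1.}{There is a solution $u\in C^\infty(Q_2)$ of $\cL u=f$ such that, for all $m$,
\[|u|_m\le C_m(|f|_{m+3}+N_{m+6}|f|_1).\]}

\pf Let $F_m=|f|_{m+1}+N_{m+4}|f|_1$. By (4) and $N_4\le1$, we have $(1+N_{m+3-j})F_j\le CF_m$ for $j<m$. So Proposition 3.1 and induction give $E_m\le C_mF_m$. Along a sequence $\nu\to0$, the solutions converge weakly to a solution of $\cL u=f$ satisfying
\[\|\p_x^mu\|+\|\p_y\p_x^mu\|\le C_mF_m\quad\text{for all }m.\]

We show that every derivative of order $m$ has norm at most $C_mF_m$. Use induction on $m$, and for fixed $m$ on the number of $y$-derivatives. Apply $\p_x^i\p_y^l$, with $i+l=m-2$, to
\[u_{yy}=f-ku_{xx}-(k_x+ck)u_x-eu .\]
The only derivative of order $m$ on the right is $\p_x^{i+2}\p_y^lu$, which has fewer $y$-derivatives. The other terms are bounded by $C|f|_m+C\sum_{j<m}N_{m-j}F_j\le CF_m$. The Sobolev inequality on $Q_2$ completes the proof. q.e.d.\medskip

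Return to the original variables. Given $f\in C^\infty(Q_1)$, extend it, solve $\cL v=(f\circ\rho)/\sigma$, and set $u=(\mu v)\circ\rho^{-1}$. By Lemma 1.1, Theorem 3.1 and (4), there are $d$ and $\eta$ such that, for $\varepsilon+|w|_d\le\eta$,
\[\begin{gathered}
|u|_m\le C_m(|f|_{m+d}+|w|_{m+d}|f|_d),\qquad|u|_2\le C|f|_d,\\
|\Phi'(w)u-f|_0\le C|\Phi(w)|_d|f|_d .
\end{gathered}\tag{12}\]
Here all norms are taken on $Q_1$. The last estimate comes from the second term of (6).

\head{4. The Nash-Moser Procedure}

We use a variant of the scheme in [18]. Extension followed by mollification gives operators $S_t$ on $Q_1$, for $t\ge1$, such that for $l\le m$
\[|S_tu|_m\le Ct^{m-l}|u|_l,\qquad|u-S_tu|_l\le Ct^{l-m}|u|_m .\]
From (3) we have $|\Phi(0)|_0\le C\varepsilon$. For $|w|_2,|u|_2\le1$ we also have
\begin{gather*}
|\Phi(w)|_m\le C_m(1+|w|_{m+2}),\qquad|\Phi'(w)u|_0\le C|u|_2,\\
|\Phi(w+u)-\Phi(w)-\Phi'(w)u|_0\le C|u|_2^2 .
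\end{gather*}

Let $n=d+2$, $t_0\ge2$, $t_{j+1}=t_j^{3/2}$ and $w_0=0$. Let $u_j$ be given by (12) with $w=w_j$ and $f=-\Phi(w_j)$, and put $w_{j+1}=w_j+S_{t_j}u_j$. We claim that if $t_0$ is large and $\varepsilon$ is then taken small, then for all $j$
\[|w_j|_n\le\eta/2,\qquad|\Phi(w_j)|_0\le t_j^{-1}.\tag{13}\]
The constants below do not depend on $j$, $t_0$ or $\varepsilon$.

Assume (13) up to the index $j$. For $i\le j$, (12) gives $|u_i|_m\le C_m(1+|w_i|_{m+n})$. Therefore
\[1+|w_{i+1}|_{m+n}\le C_mt_i^n(1+|w_i|_{m+n}).\]
Since $t_0\cdots t_{j-1}\le t_j^2$ and $C_m^j\le C_m't_j$, we obtain
\[|u_j|_m+|\Phi(w_j)|_m\le C_mt_j^{3n}\quad\text{for every }m.\]
The exponent does not depend on $m$. Interpolating with (13), with $m$ large, gives $|\Phi(w_j)|_d\le Ct_j^{-7/8}$. Hence $|u_j|_2\le Ct_j^{-7/8}$, and a second interpolation gives
\[|u_j|_m\le C_mt_j^{-4/5}\quad\text{for every }m.\tag{14}\]
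It follows that $|w_{j+1}|_n\le C\sum_it_i^{-4/5}$, and that
\[|\Phi(w_{j+1})|_0\le C\big(|\Phi(w_j)|_d^2+|u_j-S_{t_j}u_j|_2+|u_j|_2^2\big)\le Ct_j^{-8/5}.\]
For large $t_0$ these bounds imply (13) for $j+1$. The case $j=0$ holds when $\varepsilon$ is small.

By (14), $w_j$ converges in every $C^m(Q_1)$, and the limit solves (3). In the original variables $|z|+|\nabla z|=O(\varepsilon)$. This proves Theorem 0.3, and with it Theorems 0.1 and 0.2.

\head{5. Regularity Near a Hyperbolic Region}

From now on $\kappa=K\det g$. A $C^3$ isometric immersion has a $C^1$ second fundamental form $\II=L\,dx^2+2M\,dx\,dy+N\,dy^2$. It satisfies $LN-M^2=\kappa$ and the Codazzi equations. Where $L\ne0$, put
\[p=-M/L,\qquad r=1/(2L^2),\qquad D=\p_y+p\p_x .\]
Then $M=-pL$ and $N=(p^2+2\kappa r)L$, and
\begin{align*}
L_y-M_x&=-L^3(Dr-2rp_x),\\
M_y-N_x+p(L_y-M_x)&=-L(Dp+\kappa r_x+2\kappa_xr).
\end{align*}
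The Codazzi equations express $L_y-M_x$ and $M_y-N_x$ linearly in $L,M,N$. They become
\[Dp+\kappa r_x+2\kappa_xr=A_1+\kappa rB_1,\qquad Dr-2rp_x=r(A_2+\kappa rB_2).\tag{15}\]
Here $A_i,B_i$ are polynomials in $p$ whose coefficients are linear in the Christoffel symbols.

Let $g$ be smooth near the closure of a bounded open set $\Omega$, with $\kappa>0$ on $\p\Omega$. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\{\kappa\le0\}$. Consider a $C^3$ immersion of $\Omega$ with
\[|p|_1+|r|_1+|1/r|_0\le C_0 .\]
Define $\varphi\in C^1(\R^2)$ by $\varphi_y+\chi p\varphi_x=0$ and $\varphi(x,0)=x$. Then $\varphi_x$ lies between positive constants, so $\{\varphi<t\}$ meets each horizontal line in a half-line $(-\infty,a)$.

\stat{Proposition 5.1.}{Suppose that the immersion is isometric for $g$ on the part of $\Omega$ where $\varphi<t_0$ or $\kappa>0$. Suppose also that $\kappa_x\le-c_0<0$ on $\{\kappa=0,\ \varphi\le t_0\}$. Then $\chi p$ and $\chi r$ are smooth on $\{\varphi<t_0\}$. For $t<t_0$, their $C^m$ norms on $\{\varphi\le t\}$ are bounded in terms of $m,t_0,t,c_0,C_0,\chi,\Omega$ and $g$.}

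To start from $C^1$ we need a regularization that looks only to the left. Write $\p=\p_x$, and for $\epsilon>0$ put
\[Jv(x)=\int_0^\infty e^{-s}v(x-\epsilon s)\,ds,\qquad\Lambda=J\p^{m+1}\quad(m\ge1).\]
Then $J=(1+\epsilon\p)^{-1}$ and $\p J=(1-J)/\epsilon$. On any half-line $I=(-\infty,a)$, $J$ is a contraction in $L^2$ and in $L^\infty$. For $u\in C^1$, writing $v=(1+\epsilon\p)Jv$ gives
\[\p J(uv)=u\,\p Jv+J(u_xJv).\tag{16}\]
We also use the Gagliardo-Nirenberg product inequality in $L^2(I)$,
\[\|\p^iu\,\p^jv\|\le C(|u|_0\|\p^{i+j}v\|+|v|_0\|\p^{i+j}u\|),\tag{17}\]
and its version for several factors [20, Chapter 13]. These pass from $\R$ to $I$ by higher order reflection, with constants independent of $a$.

\stat{Lemma 5.1.}{Let $u,v\in H^m(I)\cap C^1$ with $|u_x|,|v_x|\le C_1$. Then, in $L^2(I)$,
\[\|\Lambda(uv_x)-u\,\p\Lambda v\|\le C(\|\Lambda u\|+\|\Lambda v\|),\]
where $C$ depends only on $m$ and $C_1$.}

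\pf Let $E=\|\Lambda u\|+\|\Lambda v\|$. By (16), $\p J(u\,\p^{m+1}v)=u\,\p\Lambda v+J(u_x\Lambda v)$. It remains to bound $\p J(\p^iu\,\p^jv)$ for $i,j\ge1$ with $i+j=m+1$.

Write $u=u^\flat+u^\sharp$, where $u^\flat=Ju$ and $u^\sharp=\epsilon Ju_x$, and split $v$ likewise. We have
\[|u^\flat_x|_0+|u^\sharp_x|_0\le C,\quad\|\p^{m+1}u^\flat\|\le E,\quad|u^\sharp|_0\le C\epsilon,\quad\|\p^mu^\sharp\|\le\epsilon E,\]
and the same for $v$. Apply (17) to the pairs $(u_x^\flat,v_x^\flat)$, $(u^\sharp,v_x^\flat)$ and $(u_x^\sharp,v_x^\sharp)$. This gives
\[\|\p(\p^iu^\flat\p^jv^\flat)\|\le CE,\qquad\|\p^iu^\sharp\p^jv^\flat\|+\|\p^iu^\sharp\p^jv^\sharp\|\le C\epsilon E .\]
The product $\p^iu^\flat\p^jv^\sharp$ is symmetric to the first mixed one. Since $\|J\|\le1$ and $\|\p J\|\le2/\epsilon$, the lemma follows. q.e.d.\medskip

\noindent\textit{Proof of Proposition} 5.1. \textit{Step 1: the elliptic region.} On $\{\kappa>0\}\cap\operatorname{supp}\chi$ the functions $p,r$ are smooth, and for some exponents $n_j$
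\[|\nabla^jp|+|\nabla^jr|\le C_j\kappa^{-n_j}.\tag{18}\]
To see this, take a point where $\kappa=\kappa_0>0$, and let $z$ be the height of the surface in the direction of the normal at that point. It is bounded in $C^3$, solves the Darboux equation, and satisfies $\nabla^2z=(1-|\nabla z|^2)^{1/2}\II$. On a ball of radius $c\kappa_0$ the equation is elliptic, with ellipticity constant at least $c\kappa_0$.

Differentiate the equation and apply the interior Schauder estimates repeatedly. Their constants depend polynomially on the ellipticity ratio, the norms of the coefficients and the reciprocal of the radius. Indeed, a linear change of variables and restriction to a polynomially smaller ball reduce each step to an operator close to the Laplacian. This proves (18).

Replace $(p,r)$ by $U=(\chi p,\chi r)$, extended by zero, and keep the names $p,r,D$. Extend $\kappa$ smoothly so that it is positive outside $\Omega$ and constant near infinity. On $\{\varphi<t_0\}$ we then have
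\[Dp+\kappa r_x+2\kappa_xr=F^1(x,y,U),\qquad Dr-2rp_x=F^2(x,y,U).\tag{19}\]
Each $F^i$ is $\chi$ times the corresponding right side of (15), plus a smooth function of $(x,y)$ with compact support in $\{\kappa>0\}$. By (18), all derivatives of the $F^i$ have bounds of the permitted kind. Note that $|\p F^1/\p r|\le C|\kappa|$.

\textit{Step 2: the differentiated system.} Assume that $U,\p U,\dots,\p^mU$ are bounded in $L^2(\{\varphi<t\})$ for every $t<t_0$. This is true for $m=1$, and we shall prove it for $m+1$.

Fix $t<t_0$. Put $P=\Lambda p$ and $R=\Lambda r$, which belong to $L^2(\{\varphi<t'\})$ for all $t'<t_0$. For a large $\tau\ge2$, let
\[W=(t-\varphi)_+^\tau,\qquad\|v\|_W^2=\int Wv^2 .\]
All integrands below are supported in a fixed bounded set. We have $DW=0$ and $W_x\le0$. On each horizontal line, $W$ is a superposition of characteristic functions of half-lines $I$. Hence the estimates on half-lines hold in $\|\cdot\|_W$, with constants independent of $\tau$.

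Below, $C$ is independent of $\tau$ and $\epsilon$. The constant $C'$ is independent of $\epsilon$, but may depend on $\tau$ and on the inductive bounds. By (16), up to an error of norm at most $C'$,
\[\Lambda(\kappa r_x+2\kappa_xr)=\kappa R_x+(m+2)\kappa_xR+J(\kappa_xR).\]
Next, $\p^mF^i=F^i_U\p^mU+T$, and $\|\p T\|_W\le C'$ by (17) applied to $U_x$. So (16) gives $\Lambda F^i=F_U^i\Lambda U$ up to an error of norm at most $C'$. Applying Lemma 5.1 to $pp_x$, $pr_x$ and $rp_x$, we obtain
\[DP+\kappa R_x+(m+2)\kappa_xR+J(\kappa_xR)=G^1,\qquad DR-2rP_x=G^2,\tag{20}\]
where
\[\|G^1\|_W\le C(\|P\|_W+\|\kappa R\|_W)+C',\qquad\|G^2\|_W\le C(\|P\|_W+\|R\|_W)+C'.\]

We also have, uniformly in $\epsilon$ and for some $n$ independent of $\tau$,
\[|P|+|R|\le C\kappa^{-n}\quad\text{where }\kappa>0.\tag{21}\]
To prove this, split $U$ by a cutoff at distance $c\kappa$ from the given point. The near part is controlled by (18). For the far part, put all derivatives on the kernel of $J$. This gives the bound $C\epsilon^{-m-1}e^{-c\kappa/\epsilon}\le C\kappa^{-m-1}$.

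\textit{Step 3: the energy estimate.} Multiply the equations (20) by $WR$ and $WP$ respectively, add, and integrate. The coefficients are $C^1$, so Friedrichs' lemma [1] justifies integration by parts. We obtain
\begin{align*}
\int W_x(rP^2-\tfrac12\kappa R^2)&+\int W\big[(m+\tfrac32)\kappa_xR^2+RJ(\kappa_xR)\big]\\
&=\int W(RG^1+PG^2+p_xPR-r_xP^2).
\end{align*}
Use $2|R(x)R(x-\epsilon s)|\le R(x)^2+R(x-\epsilon s)^2$, the monotonicity of $W$, and the Lipschitz continuity of $|\kappa_x|$. These give
\[\Big|\int WRJ(\kappa_xR)\Big|\le\int W|\kappa_x|R^2+C\epsilon\|R\|_W^2 .\]
Put $\beta=c_0/8$. By Young's inequality, for small $\epsilon$,
\[\int W(\Pi P^2+\Xi R^2)\le C',\tag{22}\]
where, with $\omega=|W_x|/W=\tau\varphi_x/(t-\varphi)\ge c\tau$,
\[\Pi=\omega r-C,\qquad\Xi=-\tfrac12\omega\kappa-(m+\tfrac32)\kappa_x-|\kappa_x|-C\kappa^2-\beta .\]

We choose three constants in turn. First take $\eta_1$ so small that, on $\{|\kappa|\le\eta_1,\ \varphi\le t\}$, we have $\chi=1$, $\kappa_x\le-c_0/2$ and $C\kappa^2\le\beta$. On this set $\Xi\ge-\frac12\omega\kappa+4\beta$.

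Next take $\tau\ge2n+1$ so large that $\Pi\ge\beta$ where $\kappa\le\eta_1$, and $\Xi\ge\beta$ where $\kappa\le-\eta_1$.

Finally take $\eta_2$ so small that $0\le\kappa\le\eta_2(t-\varphi)$ implies $\kappa\le\eta_1$ and $\omega\kappa\le\beta$.

Then $\Pi,\Xi\ge\beta$ wherever $\kappa\le\eta_2(t-\varphi)$. Elsewhere $W+|W_x|\le C'\kappa^{\tau-1}$, so by (21) both $W(P^2+R^2)$ and the integrand of (22) are bounded by $C'$. Hence $\|P\|_W+\|R\|_W\le C'$. Letting $\epsilon\to0$ bounds $\p^{m+1}U$ in $L^2(\{\varphi<t'\})$ for every $t'<t$. This completes the induction.

By (19) and (17), each $\p_y\p^mU$ is now bounded in $L^2$ as well. So all $x$-derivatives of $U$ are continuous and bounded. Differentiating (19) gives the remaining derivatives. q.e.d.

\head{6. Nonexistence}

The following proposition produces one obstruction. Its norms refer to fixed coordinates.

\stat{Proposition 6.1.}{Suppose that the curvature of a smooth metric $g$ has a nondegenerate minimum, with value $0$, at a point $o$. Let $\mathcal N$ be a neighborhood of $o$, and let $n\ge1$ be an integer. Then there is $u\in C_c^\infty(\mathcal N)$, with $|u|_n\le1/n$, such that $e^{2u}g$ has no $C^3$ isometric immersion of $\mathcal N$ satisfying
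\[|\II|\ge1/n\ \text{ on }\mathcal N,\qquad|\II|_1\le n.\tag{23}\]}

\pf \textit{Step 1: the perturbation.} Choose $v\in C_c^\infty(\mathcal N)$ with $v(o)=0$ and $\Delta v(o)=1$. The metric $g_t=e^{2tv}g$ has curvature $K_t=e^{-2tv}(K-t\Delta v)$. Near $o$, the minimum of $K_t$ is $-t+O(t^2)$, which for small $t>0$ we write as $-\delta^2$. By the Morse lemma with parameters, there are coordinates $(\xi,\eta)$, depending smoothly on $t$, in which
\[K_t=\xi^2+\eta^2-\delta^2 .\]
We shall fix a small $t$ in Step 2. Let $m=n+1$, and let $\psi\ge0$ be a smooth nonzero function supported in the unit disc. Put
\[\psi_\lambda=\lambda^{-m-2}\psi(\lambda\xi,\lambda\eta),\qquad g^\lambda=e^{2\psi_\lambda}g_t .\]
We show that $u=tv+\psi_\lambda$ works for large $\lambda$.

Suppose instead that $g^\lambda$ has an immersion satisfying (23) along a sequence $\lambda\to\infty$. Pass to a subsequence and rotate $(\xi,\eta)$, so that $\II$ at the center converges to $L_0d\xi^2+N_0d\eta^2$ with $|L_0|\ge|N_0|$. The rotation preserves the form of $K_t$ and the stated properties of $\psi$.

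By (23), $|L_0|\ge c>0$. By the Gauss equation, $N_0\ne0$ and $N_0=O(\delta^2)$. On the disc $\Omega=\{\xi^2+\eta^2<4\delta^2\}$ we therefore have $\II=L_0d\xi^2+O(\delta)$ for large $\lambda$. The constants here do not depend on $t$.

\textit{Step 2: regularity from both sides.} For each choice of sign, use on $\Omega$ the coordinates
\[x=\pm\xi,\qquad y=\eta e^{x/\delta}.\]
Then $\p_x=\pm\p_\xi-(\eta/\delta)\p_\eta$ and $\p_y=e^{-x/\delta}\p_\eta$. Hence $L=L_0+O(\delta)$ and $p=O(\delta)$. Taking $0\le\chi\le1$, the function $\varphi=\varphi^\pm$ of \S5 satisfies $\varphi^\pm=x+O(\delta^2)$ on $\Omega$. On the circle $K_t=0$,
\[\p_xK_t=2x-2(\delta^2-x^2)/\delta\le-\delta/2\quad\text{when }x\le\delta/2 .\]
Fix $t$ so small that $\overline\Omega\subset\mathcal N$, $|tv|_n\le1/(2n)$, $|L|\ge|L_0|/2$ and $|\varphi^\pm-x|\le\delta/4$. From now on constants may depend on $\delta$. The hypothesis on $\kappa_x$ in Proposition 5.1 holds for every $t_0\le\delta/4$.

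Apply that proposition to $g^\lambda$, with $t_0=\delta/4$. It shows that each $\II$ is smooth in a neighborhood of the center that does not depend on $\lambda$.

Next fix a small $\sigma>0$, and apply it to $g_t$ with $t_0=-\sigma/4$. This is allowed for large $\lambda$, since $\operatorname{supp}\psi_\lambda$ then lies in $\{\varphi^\pm>t_0,\ K_t<0\}$. It follows that all derivatives of $\II$ are bounded on $\{\varphi^\pm\le-\sigma/2,\ K_t\le0\}$, uniformly in $\lambda$.

At the center $p\to0$, and $p$ is uniformly Lipschitz. Hence $|\varphi^\pm\mp\xi|\le C(\xi^2+\eta^2)+o(1)$ as $\lambda\to\infty$. Thus, for any fixed $A$, all small $\sigma$ and all $j$,
\[|\nabla^j\II|\le C_j(\sigma)\quad\text{on }\{\xi=\pm\sigma,\ |\eta|\le3A\sigma\}\text{ for large }\lambda.\tag{24}\]

\textit{Step 3: the perturbation emits a wave.} Now take $(x,y)=(\eta,\xi)$. Since $N_0\ne0$, system (15) holds for $g^\lambda$ in these coordinates, on a fixed neighborhood of the center. There $\kappa<0$. Put $\ell=\log(-\kappa)$ and $c=\sqrt{-2\kappa r}$. Up to polynomials in $p$ and $c$ with coefficients linear in the Christoffel symbols, (15) reads
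\[Dp=cc_x+\tfrac12c^2\ell_x,\qquad Dc=cp_x+\tfrac12cD\ell .\]
The classical Riemann invariants $a=p+c$ and $b=p-c$ (see [5]) therefore satisfy
\[\begin{aligned}
a_y+ba_x&=\tfrac14(a-b)(\ell_y+a\ell_x)+\mathcal P_1,\\
b_y+ab_x&=\tfrac14(b-a)(\ell_y+b\ell_x)+\mathcal P_2,
\end{aligned}\tag{25}\]
where $\mathcal P_1,\mathcal P_2$ are polynomials of the same kind. The functions $a,b$ are bounded in $C^1$. Their values at the center converge to limits $a_0\ne b_0$.

The formula for the curvature under a conformal change gives
\[\ell=\ell_t+2\psi_\lambda+\log(1-\Delta\psi_\lambda/K_t)=\ell_t+\lambda^{-m}\Psi_\lambda(\lambda x,\lambda y).\]
Here $\ell_t$ belongs to $g_t$. The functions $\Psi_\lambda$ are supported in the unit disc, and converge in $C^\infty$ to $\Psi=\delta^{-2}g_t^{ij}(0)\p_i\p_j\psi$. Let $\mathbf 1$ be the characteristic function of the disc of radius $1/\lambda$. Then
\[|\nabla^j\ell|+|\nabla^j\Gamma|\le C_j(1+\lambda^{j-m}\mathbf 1).\]
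The integral of $\mathbf 1$ with respect to $y$ along any characteristic is at most $2/\lambda$.

Choose $A$ with $|a|,|b|\le A/2$ near the center, and consider the trapezoid
\[\mathcal T=\{|y|\le\sigma,\ |x|\le A(2\sigma-y)\}.\]
Backward characteristics stay in $\mathcal T$ until they reach its base, where (24) applies. For $2\le j\le m+1$, put $a_j=\p_x^ja$ and $b_j=\p_x^jb$. Differentiating (25) gives
\[(\p_y+b\p_x)a_j=\tfrac14(a-b)(\p_y+a\p_x)\p_x^j\ell+O(|a_j|+|b_j|)+G_j,\tag{26}\]
and a symmetric equation for $b_j$. The constant in the $O$ term depends only on the $C^1$ bounds, and not on $\sigma$. The term $G_j$ is a polynomial in the $a_i,b_i$ with $i<j$. Its coefficients are linear in derivatives of $\ell$ and $\Gamma$ of order at most $j$, up to constants.

Integrate along characteristics, and use Gronwall's inequality and induction on $j$. For $j\le m$, the first and last terms on the right of (26) are at most $C(\sigma)(1+\lambda\mathbf 1)$. So $|a_j|+|b_j|\le C(\sigma)$ on $\mathcal T$.

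For $j=m+1$, the last term obeys the same bound, and the first is at most $C(1+\lambda^2\mathbf 1)$. So
\[|a_{m+1}|+|b_{m+1}|\le C\lambda+C(\sigma),\]
with $C$ independent of $\sigma$.

Fix $s\in\R$. Integrate (26), with $j=m+1$, along the curve $dx/dy=b$ through $(s/\lambda,0)$, from $y=-\sigma$ to $y=\sigma$. After dilation by $\lambda$ this curve converges locally to the line $x=s+b_0y$. Derivatives in the direction $\p_y+b_0\p_x$ integrate to zero along that line. The increment of $a_{m+1}$ is therefore
\[\lambda\Big[\tfrac14(a_0-b_0)^2H^{(m+2)}(s)+O(\sigma)+o(1)\Big],\qquad H(s)=\int\Psi(s+b_0y,y)\,dy .\]
For the same reason, $H=\delta^{-2}g_t^{ij}(0)\zeta_i\zeta_jH_0''$, where $\zeta=(1,-b_0)$ and $H_0(s)=\int\psi(s+b_0y,y)\,dy$.

The function $H_0$ is nonzero and has compact support. So we may choose $s$ with $H^{(m+2)}(s)\ne0$. For small $\sigma$ the increment is then unbounded as $\lambda\to\infty$. But both ends of the curve lie on the segments in (24). This is a contradiction. q.e.d.\medskip

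\noindent\textit{Proof of Theorem} 0.4. Choose distinct points $o_n\to0$ as in the hypothesis. Choose disjoint closed discs $\mathcal N_n$ centered at $o_n$, which avoid the origin and shrink to it.

Let $d_n$ be the distance from $o_n$, so that $\Delta d_n^4=16d_n^2+O(d_n^4)$. Make a conformal change supported inside $\mathcal N_n$, whose exponent near $o_n$ is a small negative multiple of $d_n^4$. This turns $o_n$ into a nondegenerate minimum of the curvature, with value $0$.

We then apply Proposition 6.1 near each $o_n$, with an integer $n'\ge n$ in place of $n$. Both changes in $\mathcal N_n$ can be made as small as we like in $C^n$. Their sum $u$ is then smooth, arbitrarily small, and vanishes to infinite order at $0$. It remains to arrange that any immersion satisfies (23) near some $o_n$.

\textit{The case $\nabla^2K(0)\ne0$.} The origin is a nonisolated critical point of $K$, and $\nabla^2K(0)\ge0$. So in suitable linear coordinates $\kappa=y^2+O(|x|^3+|y|^3)$, for $g_0$ and hence for $e^{2u}g_0$. We claim that every $C^3$ isometric immersion has $\II(0)\ne0$.

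Otherwise $\II=xS+yT+o(|x|+|y|)$, for symmetric matrices $S,T$ with $\det(xS+yT)=y^2$. Then $T+xS$ is definite for all real $x$, which forces $S=0$. The Codazzi equation $L_y=M_x$ at the origin now gives $T_{11}=0$. This is impossible, since $T$ is definite.

Thus $\II(0)\ne0$, and (23) holds on $\mathcal N_n$ for all large $n$. This contradicts the construction.

\textit{The general case.} We specify where Proposition 6.1 is applied. Consider the circle of small radius $\rho$ about $o_n$. After the first conformal change, $\kappa\ge c\rho^2$ on this circle. The constants in this argument depend on $n$ but not on $\rho$. The second change will be supported inside the circle.

Consider a $C^4$ isometric immersion with $|\II|_2\le n$ on $\mathcal N_n$. On the circle $\II$ is definite, say positive. If $|\II(o_n)|\le\rho$, then $|\II|\le C\rho$ on the circle, and so the least eigenvalue of $\II$ there is at least $c'\rho$. Averaging over the circle and using Taylor's formula shows that the least eigenvalue of $\II(o_n)$ is at least $c'\rho-C\rho^2$.

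Fix $\rho$ small. In either case $|\II(o_n)|\ge2c_n$, for a constant $c_n>0$ that does not depend on the immersion. Hence $|\II|\ge c_n$ on a fixed smaller disc $\mathcal N_n'$ inside the circle. Apply Proposition 6.1 on $\mathcal N_n'$, with $n'\ge\max(n,1/c_n)$.

Any $C^4$ immersion of a neighborhood of the origin satisfies $|\II|_2\le n$ on $\mathcal N_n$ for large $n$. It therefore cannot be isometric for $e^{2u}g_0$. q.e.d.

\head{References}

\begingroup\small\parindent=0pt\parskip=4pt

[1] K. O. Friedrichs, \textit{The identity of weak and strong extensions of differential operators}, Trans. Amer. Math. Soc. \textbf{55} (1944), 132--151.

[2] R. S. Hamilton, \textit{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982), 65--222.

[3] Q. Han, \textit{Local isometric embedding of surfaces with Gauss curvature changing sign stably across a curve}, Calc. Var. PDE \textbf{25} (2006), 79--103.

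[4] Q. Han, \textit{Local solutions to a class of Monge-Amp\`ere equations of mixed type}, Duke Math. J. \textbf{136} (2007), 421--473.

[5] Q. Han, J.-X. Hong, \textit{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces}, Amer. Math. Soc., 2006.

[6] Q. Han, J.-X. Hong, C.-S. Lin, \textit{Local isometric embedding of surfaces with nonpositive Gaussian curvature}, J. Differential Geom. \textbf{63} (2003), 475--520.

[7] Q. Han, M. Khuri, \textit{On the local isometric embedding in $\R^3$ of surfaces with Gaussian curvature of mixed sign}, Comm. Anal. Geom. \textbf{18} (2010), 649--704.

[8] Q. Han, M. Khuri, \textit{Smooth solutions to a class of mixed type Monge-Amp\`ere equations}, Calc. Var. PDE \textbf{47} (2013), 825--867.

[9] M. A. Khuri, \textit{The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign to finite order on a curve}, J. Differential Geom. \textbf{76} (2007), 249--291; arXiv:1003.2244.

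[10] M. A. Khuri, \textit{Local solvability of a class of degenerate Monge-Amp\`ere equations and applications to geometry}, arXiv:1003.2243; Electron. J. Diff. Eqns. \textbf{2007}, No. 65.

[11] M. A. Khuri, \textit{Boundary value problems for mixed type equations and applications}, arXiv:1106.4000.

[12] C.-S. Lin, \textit{The local isometric embedding in $\R^3$ of $2$-dimensional Riemannian manifolds with nonnegative curvature}, J. Differential Geom. \textbf{21} (1985), 213--230.

[13] C.-S. Lin, \textit{The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly}, Comm. Pure Appl. Math. \textbf{39} (1986), 867--887.

[14] T.-Y. Lin, \textit{On the local isometric embedding in $\R^3$ of surfaces with zero sets of Gaussian curvature forming cusp domains}, arXiv:1510.07505.

[15] N. Nadirashvili, Y. Yuan, \textit{Counterexamples for local isometric embedding}, arXiv:math/0208127. Compare Calc. Var. PDE \textbf{32} (2008), 319--323.

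[16] G. Nakamura, Y. Maeda, \textit{Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces}, Trans. Amer. Math. Soc. \textbf{313} (1989), 1--51.

[17] OpenAI, \textit{A smooth metric with no local isometric immersion into three-space}, preprint, September 24, 2026, github.com/openai/math.

[18] X. Saint Raymond, \textit{A simple Nash-Moser implicit function theorem}, Enseign. Math. \textbf{35} (1989), 217--226.

[19] R. T. Seeley, \textit{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. \textbf{15} (1964), 625--626.

[20] M. E. Taylor, \textit{Partial Differential Equations III}, Springer, 1996.

\endgroup
\end{document}
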